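# On the Hodge–Tate stack of a noetherian formal scheme

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Throughout, $p$ is a fixed prime and $X$ is a noetherian $p$-adic formal scheme. Bhatt and Lurie [BL2] attach to $X$ a derived stack $X^{HT}=\mathrm{WCart}_X^{HT}$ and a map $\pi:X^{HT}\to X$. It replaces the classifying stack of the tangent bundle when there is no base field. Our problem is to read the singularities of $X$ from $\pi$. They conjectured [BL2, Conj. 10.4] that, for excellent $X$,

$$X\text{ is regular}\iff \pi\text{ is a gerbe for a $p$-completely flat group scheme.}\tag{1}$$

We prove (1) for every noetherian $X$ (Theorem 3.2). Regularity already follows if the closed fibres of $\pi$ are gerbes on ordinary rings. Flatness of $\pi$ alone characterizes local complete intersections (Theorem 3.1). We also compute the coherent cohomological dimension. If $X$ is affine and excellent, however singular, then (Theorem 4.1)

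$$\operatorname{cd}X^{HT}=\sup_{x\in X}\big(\dim\mathfrak m_x/\mathfrak m_x^2+\log_p[k(x):k(x)^p]\big).\tag{2}$$

As a consequence, a $p$-complete noetherian local ring $R$ with perfect residue field satisfies $\operatorname{cd}(\operatorname{Spf}R)^{HT}\le\dim R$ if and only if it is regular and excellent (Corollary 4.3).

The groups in (1) are not commutative in general, and we understand the group of a gerbe to be given flat locally on $X$ (see 1.0). We do not claim that it descends to a single group scheme on $X$. When $X$ is regular and $F$-finite modulo $p$, the gerbe is a classifying stack Zariski locally (3.2.1).

Particular cases of (1) are in [BL2]: the implication $\Rightarrow$ for complete regular local rings with perfect residue field (Prop. 9.5), and a converse for hypersurface singularities (Example 10.5). The bound $\operatorname{cd}\le\dim R$ was conjectured for regular $R$ in [BL2, Conj. 10.1]. Bhatt and Mathew proved the inequality $\le$ in (2) for regular local rings that are $F$-finite modulo $p$ [BM, Cor. 4.20]. Li [Li] then gave non-excellent counterexamples to Conjecture 10.1. Corollary 4.3 shows that every non-excellent regular local ring with the above hypotheses is a counterexample.

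Section 1 fixes notation and recalls what we need about divided powers and about $X^{HT}$. In Section 2 the fibres of $\pi$ are built from divided power groups, one for each generator of a free resolution of the cotangent complex. Section 3 passes from the fibres to $X$ and proves (1). Formula (2) and its corollaries occupy Section 4.

## 1. Definitions and notations

**1.0 Rings and stacks.** Rings are commutative. Tensor products and fibre products are derived, but $R/p$ means the ordinary ring $R/pR$. A *test ring* is an animated ring $S$ with $p$ nilpotent in $\pi_0S$, and a *stack* is an fpqc sheaf of spaces on test rings. For a ring $A$ we write $\operatorname{Spf}A$ for $S\mapsto\operatorname{Map}(A,S)$.

A map of stacks is *affine* if its base change to each $\operatorname{Spec}S$ is the spectrum of an animated $S$-algebra. An affine map is *flat*, resp. a *cover*, if these algebras are flat, resp. faithfully flat. Thus flat means $p$-completely flat. The three properties are stable under base change, composition and arbitrary products, and are fpqc local on the target.

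A map $Y\to X$ is a *flat gerbe* if every affine open of $X$ has a cover $Z$ with $Y\times_XZ\cong BG$, for a flat affine group scheme $G$ over $Z$.

Our theorems are either local on $X$ or concern affine $X$. From now on $X=\operatorname{Spf}R$, with $R$ noetherian and $p$-complete. The points of $X$ are the primes containing $p$, and they include all maximal ideals. At a point $x$ we write $(R_x,\mathfrak m_x,k(x))$ for the localization, $\kappa(x)$ for the perfect closure of $k(x)$, and

$$e(x)=\dim\mathfrak m_x/\mathfrak m_x^2+\log_p[k(x):k(x)^p]\in\mathbb N\cup\{\infty\}.$$

The letter $\kappa$ always denotes a perfect field of characteristic $p$.

**1.1 Divided powers.** Let $\Gamma(y)$ be the divided power algebra on one variable over $\mathbb Z_{(p)}$, and let $\mathbb G_a^\sharp=\operatorname{Spec}\Gamma(y)$. Let $\mathbb G_m^\sharp$ be the divided power hull of $1\in\mathbb G_m$. The derivation $\gamma_n(y)\mapsto\gamma_{n-1}(y)dy$ is translation invariant, and gives an exact sequence

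$$0\to\mathbb Z_{(p)}\to\Gamma(y)\to\Gamma(y)\,dy\to0.\tag{3}$$

Let $W$ be the scheme of $p$-typical Witt vectors. The maps $F:W\to W$ and $F:W^\times\to W^\times$ are faithfully flat, with kernels $\mathbb G_a^\sharp$ and $\mathbb G_m^\sharp$, and $W$ acts on $\mathbb G_a^\sharp$ through $W\to\mathbb G_a$ [BL1, §3.4]. Put

$$M(S)=\operatorname{cofib}(F:W(S)\to W(S)).$$

The underlying stack of $M$ is $B\mathbb G_a^\sharp$. If $S$ is ordinary, $M(S)$ is $1$-truncated and $\pi_1M(S)=\mathbb G_a^\sharp(S)$. Moreover $M(\kappa)=0$.

Set $K_0=B\mathbb G_a^\sharp$ and $K_{n+1}=*\times_{K_n}*$. Then $K_1=\mathbb G_a^\sharp$, and $K_n$ is affine for $n\ge1$. For $n\ge2$, $K_n$ is not an ordinary scheme over $\kappa$. Indeed it has just one point on each ordinary $\kappa$-algebra, while its cotangent complex at that point is a shift of that of $\mathbb G_a^\sharp$, hence nonzero.

**1.2 The Hodge–Tate stack** ([BL1], [BL2]). An $S$-point of the stack $\mathcal H=\mathrm{WCart}^{HT}$ is a map $\alpha:I\to W(S)$ from an invertible module, together with a null-homotopy of $I\to W(S)\to S$. It is required that $\alpha$ send local generators to Witt vectors whose coordinate of index $1$ is a unit. The point $V(1):W\to W$ is a cover of $\mathcal H$ and identifies it with $B\mathbb G_m^\sharp$. We write $\mathcal O\{1\}$ for the line bundle $I\otimes_{W(S)}S$.

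A point of $\mathcal H(S)$ gives an animated ring $\overline W(S)=W(S)/I$ and a map $\overline W(S)\to S$. For a ring $A$, an $S$-point of $A^{HT}$ is a point of $\mathcal H(S)$ with a map $A\to\overline W(S)$. Thus $X^{HT}=R^{HT}$. Composition with $\overline W(S)\to S$ defines $\pi:A^{HT}\to\operatorname{Spf}A$, and more generally, for $A\to B$,

$$\pi_{B/A}:B^{HT}\to A^{HT}\times_{\operatorname{Spf}A}\operatorname{Spf}B .$$

For the point $V(1)$ we have $\overline W(\kappa)=\kappa$. Hence a map $A\to\kappa$ determines a $\kappa$-point of $A^{HT}$, which we call *canonical*.

**Lemma 1.3** (Bhatt–Lurie [BL2, §5]; see also [Ki, 3.4.6]). *For the point $V(1)$, the map $\overline W(S)\to S$ is a square-zero extension by $M(S)$, naturally in $S$.*

*Proof.* Since $aV(1)=V(Fa)$, the fibre of the map is $M(S)$. For an ordinary $\mathbb Z_{(p)}$-algebra $S$, the ring $\overline W(S)$ is $1$-truncated. So it is functorially a square-zero extension of its $\pi_0$ by its $\pi_1[1]$. Sheafify the cartesian square which expresses this. As $F$ is faithfully flat, $\pi_0$ becomes $\mathbb G_a$ and $\pi_1[1]$ becomes $M$. We obtain $\overline W(S)=S\times_{S\oplus M(S)[1]}S$. For animated $S$, apply this degreewise to a simplicial ring representing $S$ and take geometric realizations. ∎

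**1.4 Polynomial rings.** A ring map $w:A\to W(A)$ splitting the projection gives a map

$$\sigma_A:\mathcal H\times\operatorname{Spf}A\to A^{HT},$$

by means of the composite $A\to W(A)\to W(S)\to\overline W(S)$. For $P=\mathbb Z[x_\lambda:\lambda\in\Lambda]$ we always take $w(x_\lambda)=[x_\lambda]$.

The additive map $\overline W\to\mathbb G_a$ has kernel $B\mathbb G_a^\sharp$, on which $\mathbb G_m^\sharp$ acts by scalars, and the Teichmüller map is an invariant section of it. Hence

$$P^{HT}=\operatorname{Spf}P\times B\big((\mathbb G_a^\sharp)^\Lambda\rtimes\mathbb G_m^\sharp\big),\tag{4}$$

and $\sigma_P$ is induced by the inclusion of $\mathbb G_m^\sharp$. In particular $\sigma_P$ is a cover.

If there are $n<\infty$ variables, put $\sigma=\sigma_P$ and $\mathcal V=\mathcal O\{-1\}^n$. The tensor product of $n$ copies of (3) is an exact sequence of flat sheaves on $P^{HT}$:

$$0\to\mathcal O\to\sigma_*\mathcal O\to\sigma_*\mathcal O\otimes\mathcal V\to\dots\to\sigma_*\mathcal O\otimes\textstyle\bigwedge^n\mathcal V\to0.\tag{5}$$

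**1.5 Cohomological dimension.** A quasi-coherent complex on a stack $Y$ is *connective* if its pullbacks to test rings are connective. We write $\operatorname{cd}Y$ for the supremum of the $i$ such that $H^i(Y,\mathcal E)\ne0$ for some connective $\mathcal E$.

**Lemma 1.5.1.**

i) *If there is an affine map $Y'\to Y$, then $\operatorname{cd}Y'\le\operatorname{cd}Y$.*

ii) *If $\rho:\operatorname{Spf}Q\to Y$ is a base change of $\sigma_P$, where $P$ has $n$ variables, then $\operatorname{cd}Y\le n$.*

iii) *Over $\kappa$, the groups $H^n(B(\mathbb G_a^\sharp)^n,\mathcal O)$ and $H^{n+1}(B((\mathbb G_a^\sharp)^n\rtimes\mathbb G_m^\sharp),\mathcal O\{n\})$ are nonzero.*

*Proof.* Direct image along an affine map preserves connectivity, commutes with base change and satisfies the projection formula. This gives i). It also shows, by (5), that every $\mathcal E$ on $Y$ has a finite filtration with graded pieces $\rho_*\rho^*(\mathcal E\otimes\bigwedge^i\mathcal V)[-i]$, for $0\le i\le n$. This gives ii).

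For iii), take $(\mathbb G_a^\sharp)^n$-invariants in (5). The result is $\bigwedge^*\mathcal V$ with zero differential, so the top cohomology of $(\mathbb G_a^\sharp)^n$ is $\mathcal O\{-n\}$, in degree $n$. Let $u$ be the coordinate of $\mathbb G_m^\sharp$. By (3) with $y=u-1$, the invariant operator $u\,d/du$ gives a resolution of the trivial representation by two copies of the regular one. So $\mathbb G_m^\sharp$ has cohomological dimension $1$, and $H^1(B\mathbb G_m^\sharp,\mathcal O)=\kappa$. The Leray spectral sequence finishes the proof. ∎

**1.6 The cotangent complex of a point.** Let $x$ be a prime containing $p$ of a noetherian ring $A$. Let $\kappa$ be a perfect extension of $k=k(x)$. Then $L_{\kappa/k}=\Omega_{k/\mathbb F_p}\otimes\kappa[1]$. It follows that $\pi_0L_{\kappa/A}=0$, that $\pi_nL_{\kappa/A}=\pi_nL_{k/A}\otimes\kappa$ for $n\ge2$, and that there is an exact sequence

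$$0\to\mathfrak m_x/\mathfrak m_x^2\otimes\kappa\to\pi_1L_{\kappa/A}\to\Omega_{k/\mathbb F_p}\otimes\kappa\to0.\tag{6}$$

Thus $\dim\pi_1L_{\kappa/A}=e(x)$. The criteria of André and Quillen [A, VI.26–27] take the following form.

- $A_x$ is regular $\iff\pi_2L_{\kappa/A}=0\iff\pi_nL_{\kappa/A}=0$ for all $n\ge2$.
- $A_x$ is a complete intersection $\iff\pi_nL_{\kappa/A}=0$ for all $n\ge3$.

Since $L_{\kappa/\mathbb Z}=\kappa[1]$, we also have an exact sequence

$$0\to\pi_2L_{\kappa/A}\to\pi_1(L_{A/\mathbb Z}\otimes\kappa)\to\pi_1L_{\kappa/\mathbb Z}\to\pi_1L_{\kappa/A}\to\Omega_{A/\mathbb Z}\otimes\kappa\to0.\tag{7}$$

In it, the generator of $\pi_1L_{\kappa/\mathbb Z}$ goes to the class of $p$ in $\mathfrak m_x/\mathfrak m_x^2$. Finally, for any polynomial ring $P$ mapping to $\kappa$, the complex $L_{\kappa/P}$ is concentrated in degree $1$. Its dimension is one more than the number of variables.

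## 2. The fibres of the Hodge–Tate map

**Lemma 2.0.** *Let $A\to B$ be a ring map, and let $T$ be the fibre of $\pi_{B/A}$ over an $S$-point of its target. Put $L=L_{B/A}\otimes_BS$.*

i) *If $L=0$, then $T=\operatorname{Spec}S$.*

ii) *If $\pi_0L=0$, then $T$ is affine.*

iii) *If $L$ is a sum of copies of $S[1]$, then $T\to\operatorname{Spec}S$ is a cover.*

iv) *If $S=\kappa$ and the point is canonical, then $T=\operatorname{Map}_\kappa(L,M)$, naturally in $A\to B\to\kappa$. Hence $T\cong\prod_{n\ge0}K_n^{\Lambda_n}$, where $\Lambda_n$ is a basis of $\pi_nL$.*

*Proof.* Assertions i)–iii) are fpqc local, so we may assume that the underlying point of $\mathcal H$ is $V(1)$. For an $S$-algebra $S'$, the space $T(S')$ consists of the $A$-linear lifts of $B\to S'$ to $\overline W(S')$. By Lemma 1.3 there is an obstruction $o:L\to M(S)[1]$, and $T(S')$ is the space of null-homotopies of $L\to M(S')[1]$. This proves i). It also proves iv), because $M(\kappa)=0$.

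If $\pi_0L=0$, choose a free resolution of $L$. That is, write $L=\operatorname{colim}L_n$, where $L_0=0$ and $L_n/L_{n-1}$ is a sum of copies of $S[n]$. Then $T=\lim T_n$, where $T_n$ classifies null-homotopies of $o|_{L_n}$. Over any point of $T_{n-1}$, the fibre of $T_n$ is a product of base changes of $*\to K_{n-1}$, one for each generator of degree $n$. For $n=1$ this map is the universal $\mathbb G_a^\sharp$-torsor, which is a cover. For $n\ge2$ it is a map between affine stacks. An inverse limit of affine maps is affine, so ii) and iii) follow. ∎

The next lemma is a form of the construction of points of $A^{HT}$ from prisms in [BL2, 3.10 and 9.5].

**Lemma 2.1.** *Let $w:A\to W(A)$ split the projection. Let $d\in A$ be a nonzerodivisor such that the coordinate of index $1$ of $w(d)$ is invertible modulo $(p,d)$. Then $\pi$ induces an isomorphism*

$$(A/d)^{HT}\times_{A^{HT}}(\mathcal H\times\operatorname{Spf}A)\cong\operatorname{Spf}(A/d).$$

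*In other words, $(A/d)^{HT}\to\operatorname{Spf}(A/d)$ has a section which is a base change of $\sigma_A$.*

*Proof.* An $S$-point of the left side consists of $\alpha:I\to W(S)$, a null-homotopy $\nu$ of $I\to S$, a map $g:A\to S$, and a null-homotopy of the image of $d$ in $\overline W(S)$. Let $\tilde d\in W(S)$ be the image of $w(d)$. The last datum is a point $y$ of $I$ with a path from $\alpha(y)$ to $\tilde d$.

It follows that $g(d)=0$ in $\pi_0S$, so the coordinate of index $1$ of $\tilde d$ is a unit. For every map $S\to\kappa$, both $\tilde d$ and $\alpha(I)$ generate $pW(\kappa)$, so $y$ generates $I\otimes W(\kappa)$. The kernel of $\pi_0W(S)\to\pi_0S$ lies in the Jacobson radical. Hence $y$ generates $I$, and $(I,\alpha,y)$ is uniquely identified with $(W(S),\tilde d,1)$.

What remains is $g$ and the null-homotopy $\nu$ of $g(d)$, that is, a map $A/d\to S$. Conversely, any such map gives a point of the left side. ∎

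**2.2 The fibres and their groups.** Lemma 2.1 with $A=\mathbb Z$ and $d=p$ gives $\mathbb F_p^{HT}=\operatorname{Spec}\mathbb F_p$. Since $L_{\kappa/\mathbb F_p}=0$, Lemma 2.0 i) gives $\kappa^{HT}=\operatorname{Spec}\kappa$. For a map $A\to\kappa$ put

$$Y_A=A^{HT}\times_{\operatorname{Spf}A}\operatorname{Spec}\kappa .$$

Thus $Y_\kappa=\operatorname{Spec}\kappa$ and $Y_{\mathbb Z}=B\mathbb G_m^\sharp$, and the canonical point of $Y_A$ is the map $\pi_{\kappa/A}:Y_\kappa\to Y_A$.

Let $\Phi_A$ be the fibre of $Y_A\to Y_{\mathbb Z}$ over the canonical point. Let $\mathcal G_A=Y_\kappa\times_{Y_A}Y_\kappa$ be the derived automorphism group of the canonical point of $Y_A$. Lemma 2.0 iv), applied to $\mathbb Z\to A$ and to $A\to\kappa$, gives

$$\Phi_A=\operatorname{Map}_\kappa(L_{A/\mathbb Z}\otimes\kappa,M),\qquad\mathcal G_A=\operatorname{Map}_\kappa(L_{\kappa/A},M).\tag{8}$$

Write $G_A$ for the restriction of $\mathcal G_A$ to ordinary $\kappa$-algebras. Since $\pi_0L_{\kappa/A}=0$,

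$$G_A(S)=\operatorname{Hom}_\kappa(\pi_1L_{\kappa/A},\mathbb G_a^\sharp(S)).\tag{9}$$

These identifications preserve base points and are natural in $A$. Those for $\mathcal G_A$ and $G_A$ need not preserve the group law.

**Proposition 2.3.** *Let $x$ be a prime containing $p$ of a noetherian ring $A$, and let $\kappa=\kappa(x)$. The following are equivalent.*

a) *$A_x$ is regular.*

b) *The canonical point $\operatorname{Spec}\kappa\to Y_A$ is a cover. Thus $Y_A=BG_A$, with $G_A$ an affine group scheme over $\kappa$.*

c) *$\mathcal G_A$ is an ordinary scheme.*

d) *Every point of $Y_A$ with values in an ordinary $\kappa$-algebra is fpqc locally isomorphic to the canonical point.*

*Proof.* If $A_x$ is regular, $L_{\kappa/A}$ is a sum of copies of $\kappa[1]$, and b) follows from Lemma 2.0 iii). Clearly b) implies c) and d).

Now suppose that $A_x$ is not regular, so that $N=\pi_2L_{\kappa/A}\ne0$. By (8), $K_2$ is a retract of $\mathcal G_A$. Hence c) fails, by 1.1.

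To see that d) fails we exhibit a point. Let $S=\kappa[\varepsilon]/(\varepsilon^2)$. The Teichmüller vector $[\varepsilon]$ is a nonzero element of $\mathbb G_a^\sharp(S)=\pi_1M(S)$. By (7), $N$ is the kernel of

$$\pi_1(L_{A/\mathbb Z}\otimes\kappa)\to\pi_1L_{\kappa/\mathbb Z}.$$

As $\kappa$ is a field, there is a map $\theta:L_{A/\mathbb Z}\otimes\kappa\to M(S)$ such that $\pi_1\theta$ is nonzero on $N$. By (8) it defines a point of $\Phi_A(S)$, and so of $Y_A(S)$.

Suppose this point becomes canonical over a faithfully flat $S$-algebra $S'$. We have $\Phi_A\times_{Y_A}Y_\kappa=\Phi_\kappa$, so $\theta$ lifts to $\Phi_\kappa(S')$. By (8), the map $L_{A/\mathbb Z}\otimes\kappa\to M(S')$ then factors through $L_{\kappa/\mathbb Z}$, and therefore kills $N$. This is impossible, since $\mathbb G_a^\sharp(S)\to\mathbb G_a^\sharp(S')$ is injective. ∎

For the next lemma we use a theorem of Gabber [G, Remark 13.6]. *If a noetherian $\mathbb F_p$-algebra $B$ equals $B^p[b_1,\dots,b_e]$, there is a surjection onto $B$ from a regular noetherian $\mathbb F_p$-algebra having a $p$-basis which maps to $b_1,\dots,b_e$.*

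**Lemma 2.4.** *Suppose that $R/p$ is $F$-finite, and let $x\in X$. After replacing $X$ by an affine neighbourhood of $x$, there is a surjection $Q\to R$ from a $p$-complete noetherian ring such that:*

i) *$Q_x$ is regular and has the same embedding dimension as $R_x$;*

ii) *$Q^{HT}\to\operatorname{Spf}Q$ has a section which is a base change of $\sigma_P$, where $P$ has $e(x)$ variables.*

*Proof.* We first present $R$ as a quotient of a ring that is formally étale over a polynomial ring. We then find a relation to which Lemma 2.1 applies.

Choose $u_1,\dots,u_r\in R$ lifting a $p$-basis of $k(x)$, and $t_1,\dots,t_m\in R$ generating $\mathfrak m_x$ minimally. Thus $r+m=e(x)$. The monomials in the $u_j$ and $t_i$ span the fibre at $x$ of the finite module $F_*(R/p)$. After shrinking $X$ we may therefore assume that

$$R/p=(R/p)^p[u,t],\qquad p=\sum a_it_i\quad(a_i\in R).$$

Let $P=\mathbb Z[u,t]$, and let $A_0\to R/p$ be given by Gabber's theorem. The relative Frobenius of $P/p\to A_0$ is an isomorphism, so $L_{A_0/(P/p)}=0$. By deformation theory, $A_0$ lifts to a $p$-complete $p$-torsion-free $P$-algebra $A$, which is noetherian and regular. The surjection lifts to a surjection of $P$-algebras $A\to R$.

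For the same reason, $w:P\to W(P)$ extends uniquely to a splitting $w:A\to W(A)$. Here we use that $W(A)=\lim W_n(A/p^n)$ is a limit of nilpotent thickenings of $A_0$. By Lemma 2.0 i), $A^{HT}=P^{HT}\times_{\operatorname{Spf}P}\operatorname{Spf}A$. So $\sigma_A$ is a base change of $\sigma_P$.

Lift the $a_i$ to $\tilde a_i\in A$ and put $d=p-\sum\tilde a_it_i$. This element maps to $0$ in $R$. With $\kappa=\kappa(x)$, the composite $A\to W(A)\to W(\kappa)$ kills the $t_i$, so it sends $d$ to $p$. Hence the coordinate of index $1$ of $w(d)$ is nonzero at $x$. Invert it and complete $p$-adically, both in $A$ and in $R$. Then $d$ is nonzero on each component of the regular ring $A$, so it is a nonzerodivisor. Lemma 2.1 gives ii) for $Q=A/d$.

Finally, $L_{\kappa/A}=L_{\kappa/P}$, so $\dim A_x=m+1$ by (6). The map $A_x\to W(\kappa)$ is local and sends $d$ to $p$, so $d$ is not in the square of the maximal ideal. This gives i). ∎

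## 3. Regular rings and complete intersections

**Lemma 3.0.** *An affine map of stacks over $X$ is a cover if its base change to $\operatorname{Spec}\kappa(x)$ is a cover for every $x\in X$.*

*Proof.* We may assume that the map is given by a map $B\to C$ of test rings over $R$. By descent, $B\otimes_Rk(x)\to C\otimes_Rk(x)$ is faithfully flat for every $x$. This gives surjectivity on spectra.

Call a discrete $\pi_0B$-module $N$ *good* if $C\otimes_BN$ is discrete. By [Lu, 7.2.2.15], flatness amounts to every $N$ being good. Good modules are closed under extensions, filtered colimits and kernels of surjections.

Suppose that some module is not good. Since $R$ is noetherian, there is an ideal $J\subset R$ maximal among those which kill such a module $N$. If $ab\in J$ with $a,b\notin J$, then $aN$ and $N/aN$ are killed by larger ideals, and $N$ would be good. So $J$ is prime. It contains a power of $p$, so it is a point $x$.

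A module which is killed by $J$ and is torsion over $R/J$ is a filtered union of modules killed by larger ideals, so it is good. The localization $N_x$ is a module over $B\otimes_Rk(x)$, so it is good too. The kernel and cokernel of $N\to N_x$ are torsion. Hence the image of this map is good, and then so is $N$, a contradiction. ∎

Choose a surjection $P\to R$ from a polynomial ring, possibly in infinitely many variables. Composing the point $V(1)$ with $\sigma_P$ gives a cover $\operatorname{Spf}P\to P^{HT}$. Put

$$Z=X^{HT}\times_{P^{HT}}\operatorname{Spf}P.$$

Then $Z\to X^{HT}$ is a cover. The map $Z\to X$ is a base change of $\pi_{R/P}$, so it is affine by Lemma 2.0 ii). It follows that $Z\times_{X^{HT}}Z\to Z\times_XZ$ is affine, and so the diagonal of $\pi$ is affine. As usual, $\pi$ is called *flat* if $Z\to X$ is flat. This does not depend on the chosen cover.

**Theorem 3.1** (*Complete intersections*). *The map $\pi$ is flat if and only if every $R_x$ is a complete intersection. In that case $Z\to X$ is a cover.*

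*Proof.* Let $x\in X$ and $\kappa=\kappa(x)$. By Lemma 2.0 iv), the fibre of $Z$ over $\kappa$ is $\prod_{n\ge1}K_n^{\Lambda_n}$, where $\Lambda_n$ is a basis of $\pi_n(L_{R/P}\otimes\kappa)$. This fibre is nonempty. By 1.1, it is flat over $\kappa$ exactly when $\Lambda_n=\emptyset$ for all $n\ge2$.

Since $L_{\kappa/P}$ is concentrated in degree $1$, we have $\pi_n(L_{R/P}\otimes\kappa)=\pi_{n+1}L_{\kappa/R}$ for $n\ge2$. So by 1.6 the fibre is flat exactly when $R_x$ is a complete intersection. Now apply Lemma 3.0. ∎

**Theorem 3.2** (*The regularity criterion*). *For a noetherian $p$-adic formal scheme $X$, the following are equivalent.*

1. *$X$ is regular.*
2. *$\pi:X^{HT}\to X$ is a flat gerbe.*
3. *The diagonal of $\pi$ is flat.*
4. *For each closed point $x$, any two points of $X^{HT}\times_X\operatorname{Spec}\kappa(x)$ with values in an ordinary $\kappa(x)$-algebra are fpqc locally isomorphic.*

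*Proof.* By Lemma 2.0 i), the formation of $X^{HT}$ commutes with open immersions, so we may keep $X=\operatorname{Spf}R$. Condition 2 implies 3 and 4 by descent and base change.

At any point $x$, the map $\mathcal G_R\to\operatorname{Spec}\kappa(x)$ is a base change of the diagonal of $\pi$. So 3 implies condition c) of Proposition 2.3, and 4 implies condition d) at the closed points. In either case $R$ is regular at every maximal ideal, which is 1.

Assume 1. By Proposition 2.3, the fibre of $\pi$ over each $\kappa(x)$ is the classifying stack of an affine group scheme over a field. Its diagonal is therefore a cover. By Lemma 3.0, the diagonal of $\pi$ is a cover.

The tautological section $Z\to X^{HT}\times_XZ$ is a base change of this diagonal, so it is a cover as well. Hence $X^{HT}\times_XZ=BG$, where $G$ is the automorphism group of the section, and $G$ is flat and affine over $Z$. By Theorem 3.1, $Z\to X$ is a cover. This proves 2. ∎

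**3.2.1 Addendum.** *If $X$ is regular and $R/p$ is $F$-finite, every point has a Zariski neighbourhood $U$ such that $U^{HT}=BG$ for a flat affine $U$-group scheme $G$.*

*Proof.* In Lemma 2.4, $Q_x\to R_x$ is a surjection between regular local rings of the same dimension. So $Q=R$ after shrinking. The section given by Lemma 2.4 ii) is a cover, and we take $G$ to be its automorphism group. ∎

## 4. Cohomological dimension

**Proposition 4.0.** *Let $x\in X$, $e=e(x)$, and let $Y_R$ be the fibre of $\pi$ over $\kappa=\kappa(x)$. Then $\operatorname{cd}Y_R\ge e$. If $e$ is finite, then $H^e(Y_R,\mathcal O\{e-1\})\neq0$.*

*Proof.* If $e=\infty$, then $\Omega_{R/\mathbb Z}\otimes\kappa$ is infinite dimensional by (7). By (8), $B(\mathbb G_a^\sharp)^n$ is a retract of $\Phi_R$ for every $n$. The map $\Phi_R\to Y_R$ is affine, so $\operatorname{cd}Y_R=\infty$ by Lemma 1.5.1.

Let $e$ be finite. We shall exhibit a classifying stack as a retract of $Y_R$. The cotangent complex of $R\to\widehat{R_x}$ has zero fibre at the closed point, by flat base change. So by Lemma 2.0 i) we may replace $R$ by $\widehat{R_x}$. Then $R/p$ is $F$-finite.

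Suppose given a map $B\to R$, with $B$ noetherian and regular at the image of $x$, which induces an isomorphism $\pi_1L_{\kappa/B}\cong\pi_1L_{\kappa/R}$. By (9), the homomorphism $G_R\to G_B$ is an isomorphism. The canonical point gives a map $BG_R\to Y_R$, because the Čech nerve of $\operatorname{Spec}\kappa\to BG_R$ consists of ordinary schemes. By Proposition 2.3, $Y_B=BG_B$. So the composite

$$BG_R\to Y_R\to Y_B$$

is an isomorphism. It follows that $H^e(Y_B,\mathcal O\{e-1\})$ is a direct summand of $H^e(Y_R,\mathcal O\{e-1\})$. It remains to find $B$ for which the former is nonzero.

If $p\notin\mathfrak m_x^2$, then $\Omega_{R/\mathbb Z}\otimes\kappa$ has dimension $e-1$ by (7). Choose $B=\mathbb Z[x_1,\dots,x_{e-1}]\to R$ so that the $dx_i$ map to a basis. By (7) this map has the required property. By (4), $G_B=(\mathbb G_a^\sharp)^{e-1}\rtimes\mathbb G_m^\sharp$, and Lemma 1.5.1 iii) applies.

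If $p\in\mathfrak m_x^2$, take for $B$ the ring $Q$ of Lemma 2.4. By (6) it has the required property, and $p$ lies in the square of the maximal ideal of $Q_x$. By (7) and (9), the homomorphism $G_B\to G_{\mathbb Z}=\mathbb G_m^\sharp$ is trivial. Hence $\mathcal O\{1\}$ is trivial on $Y_B$, and $G_B$ is the automorphism group of the base point of $\Phi_B$. By (8) and (7), there are isomorphisms of groups

$$G_B\cong\operatorname{Hom}_\kappa(\Omega_{B/\mathbb Z}\otimes\kappa,\mathbb G_a^\sharp)\cong(\mathbb G_a^\sharp)^e.$$

Lemma 1.5.1 iii) applies again. ∎

**Theorem 4.1.** *Let $R$ be a $p$-complete noetherian ring and $X=\operatorname{Spf}R$. Then*

$$\operatorname{cd}X^{HT}\ge\sup_{x\in X}e(x).$$

*Equality holds if $R/p$ is a Nagata ring, in particular if $R$ is excellent. If $R/p$ is $F$-finite, equality holds, and the supremum is finite and attained at a closed point.*

*Proof.* The inequality follows from Proposition 4.0, since each fibre is affine over $X^{HT}$.

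Suppose that $R/p$ is $F$-finite, and let $x$ be a closed point. On a neighbourhood $U$ of $x$, take $Q$ as in Lemma 2.4. The map $U^{HT}\to Q^{HT}$ is affine by Lemma 2.0 ii). So Lemma 1.5.1 gives

$$\operatorname{cd}U^{HT}\le\operatorname{cd}Q^{HT}\le e(x).$$

Finitely many such $U$ cover $X$, and we may take them to be principal opens. It remains to see that a bound $\operatorname{cd}\le c$ is local on $X$.

Global sections on $X^{HT}$ are derived $p$-complete, so the bound can be checked on $X^{HT}\times\operatorname{Spec}\mathbb F_p$. This stack is covered by the affine derived scheme $Z\times\operatorname{Spec}\mathbb F_p$, with $Z$ as in Section 3. A connective complex on it is the limit of its Postnikov tower, so it is enough to check the bound on discrete sheaves. Their cohomology is computed by the Čech complex of the cover. That is a complex of $R/p$-modules whose formation commutes with localization in $R$, as required.

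Finally, suppose that $R/p$ is Nagata. We may assume that all the $e(x)$ are finite, so that all the $k(x)$ are $F$-finite. For a prime $\mathfrak p\ni p$, the ring $(R/\mathfrak p)^{1/p}$ lies in the integral closure of $R/\mathfrak p$ in a finite field extension. Hence it is finite over $R/\mathfrak p$. The module $R/p$ has a finite filtration with quotients of the form $R/\mathfrak p$. So $R/p$ is $F$-finite, and the previous case applies. ∎

**Corollary 4.2.** *Let $R$ be an excellent $p$-complete local ring with perfect residue field and embedding dimension $m$. Then*

$$\operatorname{cd}X^{HT}=m\qquad\text{and}\qquad H^m(X^{HT},\mathcal O\{m-1\})\ne0.$$

*In particular, $R$ is regular if and only if $H^i(X^{HT},\mathcal O\{n\})=0$ for all $i>\dim R$ and all $n$.*

*Proof.* By [Ku, Cor. 2.6], $R/p$ is $F$-finite, so $\operatorname{cd}X^{HT}=m$ by Theorem 4.1. Let $j:Y_R\to X^{HT}$ be the closed fibre. Since $R\to\kappa$ is surjective, the map $\mathcal O\{m-1\}\to j_*\mathcal O\{m-1\}$ has connective fibre. It is therefore surjective on $H^m$, and Proposition 4.0 applies. ∎

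**Corollary 4.3.** *Let $R$ be a $p$-complete noetherian local ring with perfect residue field $k$. Then $\operatorname{cd}X^{HT}\le\dim R$ if and only if $R$ is regular and excellent.*

*Proof.* The "if" part follows from Corollary 4.2. Conversely, assume the bound and put $n=\dim R$. By Theorem 4.1, $e(x)\le n$ for all $x$. At the closed point this says that $R$ is regular. So is its completion $\hat R$. We show that the formal fibres of $R/p$ are geometrically regular.

Let $y$ be a prime of $\hat R$ containing $p$, lying over $x$, and put $\kappa=\kappa(y)$. The ring $\hat R/y$ is finite over a subring $k[[z_1,\dots,z_c]]$. Hence $[k(y):k(y)^p]=p^c$ and $\dim\hat R_y=n-c$, so that $e(y)=n$.

Since $k$ is perfect, $\hat R/p$ is generated over its $p$-th powers by generators of the maximal ideal of $R$. Thus $\Omega_{\hat R/R}\otimes\kappa=0$. Consider the triangle

$$L_{\hat R/R}\otimes\kappa\to L_{\kappa/R}\to L_{\kappa/\hat R}.$$

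By 1.6, its last two terms are concentrated in degree $1$, with dimensions $e(x)\le n$ and $e(y)=n$. The map between them is surjective, because $\Omega_{\hat R/R}\otimes\kappa=0$. So it is an isomorphism, and $L_{\hat R/R}\otimes\kappa=0$.

Now let $K$ be a finite extension of some $k(x)$, and put $D=\hat R\otimes_RK$. By flat base change, $L_{D/K}$ has zero fibre at every prime of $D$. Hence, for the perfect closure $\kappa'$ of any residue field of $D$, the complex $L_{\kappa'/D}=L_{\kappa'/K}$ is concentrated in degree $1$. By 1.6, $D$ is regular.

The local ring $R/p$ thus has geometrically regular formal fibres, so it is quasi-excellent. By Gabber's theorem [KS], a noetherian ring which is complete along an ideal with quasi-excellent quotient is quasi-excellent. So $R$ is quasi-excellent. Being regular, it is excellent. ∎

*Remark 4.4.* The number $e(x)$ is the dimension of the fibre at $x$ of the module of Frobenius–Witt differentials. That module gives the regularity criteria of Saito [Sa] and of Hochster and Jeffries [HJ]. Derived versions are due to Shimada [Sh] and Mao (see [IS, Thm. 1.1]), and a criterion in terms of the Nygaard filtration is given in [BM, Prop. 4.19]. The proofs above do not use these results. The corresponding role is played here by $L_{\kappa/R}$, which controls the inertia of $X^{HT}$ through (8).
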